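\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmIntro}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\bb}{\mathfrak b}\newcommand{\Fix}{\mathrm{Fix}}

\title{On fields interpretable in groups acting acylindrically on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that no infinite field is interpretable in a right-angled Artin group, or in a hyperbolic group, with or without torsion. We also prove that an infinite field interpretable in a free product is interpretable in one of the factors, and that an infinite field interpretable in a torsion-free relatively hyperbolic group is interpretable in a peripheral subgroup. These results follow from one theorem: for a large class of acylindrical actions on hyperbolic spaces, every interpretable field lives in a ball.
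\end{abstract}

\section{Introduction}

This paper is about the fields that can be interpreted in negatively curved groups. The subject grew out of the solution of Tarski's problem by Sela and by Kharlampovich and Myasnikov, and of Sela's proof that torsion-free hyperbolic groups are stable. Perin, Pillay, Sklinos and Tent \cite{PPST} proposed the following.

\begin{conjecture}
The theory of a torsion-free hyperbolic group interprets no infinite field.
\end{conjecture}

They showed that the generic type is foreign to every interpretable abelian group. Sklinos \cite{Sk} proved the conjecture for free groups, after Byron and Sklinos \cite{BS} had treated definable fields. These proofs rest on Sela's envelopes and his description of imaginaries \cite{SelaIm}, which concern torsion-free hyperbolic groups. For acylindrically hyperbolic groups, Andr\'e and Fruchter \cite{AF} analysed sentences with few quantifiers.

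Behind the conjecture lies a broader question: can negative curvature ever create a field? We answer it for the following classes.

\begin{thmIntro}\label{Main}
\begin{itemize}
\item[(i)] No infinite field is interpretable in a hyperbolic group, with or without torsion.
\item[(ii)] No infinite field is interpretable in a right-angled Artin group.
\item[(iii)] An infinite field interpretable in a free product $A*B$ of arbitrary groups is interpretable in $A$ or in $B$.
\item[(iv)] An infinite field interpretable in a torsion-free group which is hyperbolic relative to $G_1,\dots,G_m$ is interpretable in some $G_i$.
\end{itemize}
\end{thmIntro}

For example, by (iv), limit groups and fundamental groups of finite volume real hyperbolic manifolds interpret no infinite field. \emph{Interpretable} always means interpretable with parameters from the structure in question. We make no claim about parameters in elementary extensions, which the conjecture of \cite{PPST} also allows.

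Let $\cA$ be a possibly infinite generating set of a group $G$, with word length $\|\cdot\|$. For a finite subgroup $F$, put $\Fix_r(F)=\{g:\|g^{-1}fg\|\le r\text{ for all }f\in F\}$. We call $(G,\cA)$ \emph{tame} if:
\begin{itemize}
\item the Cayley graph is hyperbolic, and the action on it is acylindrical and non-elementary;
\item for every $r$ there is $R$ such that the finite subgroups $F$ with $\operatorname{diam}\Fix_r(F)>R$ lie in finitely many conjugacy classes, and for each of them $\Fix_r(F)$ lies in a bounded neighbourhood of $C_G(F)$.
\end{itemize}
The second condition is automatic if $G$ is torsion-free, so every torsion-free acylindrically hyperbolic group has a tame generating set \cite{Os16}. It also holds for a hyperbolic group with a finite generating set, and for $A*B$ with $\cA=A\cup B$.

A \emph{bounded expansion} of $G$ adds new sorts and relations, in such a way that the $G$-coordinates of each new relation are bounded. Elements of the new sorts have length $0$, and the length of a tuple is the largest length of an entry. An interpretable set is \emph{bounded} if its elements have representatives of uniformly bounded length.

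\begin{thmIntro}\label{Bounded}
Every field interpretable in a bounded expansion of a tame group is bounded.
\end{thmIntro}

The proof also gives a counterpart of the main theorem of \cite{PPST}, with no stability assumption.

\begin{thmIntro}\label{Abelian}
In a bounded expansion of a tame group $G$, no definable map from an interpretable abelian group is onto $G$.
\end{thmIntro}

We use neither Sela's quantifier elimination nor his description of imaginaries. Instead we find an elementary subgroup $K$ of a nonstandard extension of $G$ which has an explicit presentation and many automorphisms. An unbounded field has an element that is moved by these automorphisms. The sum and the product of many copies of that element are very symmetric. To show that so much symmetry is impossible, we apply the theory a second time, to $K$ acting on a simplicial tree.

The idea of summing permuted copies comes from \cite[Section 4]{PPST}. The pieces of $K$ are modelled on Sela's towers, the generic words on those of Merzlyakov \cite{Me}, and the use of shortest witnesses on the shortening argument of Rips and Sela \cite{RS}. Lemma \ref{Index} is a relative of a theorem of Reynolds \cite{Re}, and its proof adapts the periodicity argument of Morse and Hedlund.

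The paper is organised as follows. Section \ref{Geo} describes the asymptotic cones of a tame group. In Section \ref{Pieces} we construct $K$, and in Section \ref{Elem} we show that it is elementary. Section \ref{Sym} deals with symmetric imaginaries. The three theorems are proved in Section \ref{Fields}.

\section{Some geometry of tame groups}\label{Geo}

Fix a tame pair $(G,\cA)$ and a bounded expansion of $G$. We work in a nonstandard extension of the whole situation, including the length function. We take it sufficiently saturated, with sufficiently homogeneous reducts, and write $M$ for the extension of $G$. All substructures of $M$ considered below contain the new sorts, and our partial isomorphisms fix these sorts pointwise.

Every element of $G$ is elliptic or loxodromic. A loxodromic element $g$ has a stable translation length $\tau(g)$ and lies in a unique maximal virtually cyclic subgroup $E(g)$. The elements of finite order in $E(g)$ which fix both ends of the axis form a subgroup $E_0(g)$ of uniformly bounded order \cite[Section 6]{Os16}. We use two standard facts, in which $r_0$ and $C_0$ depend only on $(G,\cA)$.
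\begin{itemize}
\item[(F1)] Let $g$ move both ends of a geodesic by at most $D$. The points of the geodesic at distance at least $D$ from its ends are moved by at most $r_0$ if $g$ is elliptic. They lie within $r_0$ of the axis if $g$ is loxodromic.
\item[(F2)] If the axes of loxodromic elements $g,h$ fellow-travel for a length greater than $C_0(\tau(g)+\tau(h)+1)$, then $E(g)=E(h)$.
\end{itemize}

Fix an infinite $\lambda$, and put
$$H=\{g\in M:\|g\|=O(\lambda)\},\qquad |g|=\mathrm{st}(\|g\|/\lambda),\qquad P=\{g\in H:|g|=0\}.$$
Then $Y=H/P$, with $d(gP,hP)=|g^{-1}h|$, is an $\mathbb R$-tree. The group $H$ is transitive on $Y$, and $P$ is the stabilizer of the base point $o$. An \emph{arc} is a nondegenerate segment, and its stabilizer means its pointwise stabilizer. Two sets \emph{overlap} if they share an arc. An \emph{axial line} is the limit in $Y$ of the axis of a loxodromic $u\in H$ with $\tau(u)=o(\lambda)$.

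\begin{lemma}\label{Cone}
\begin{itemize}
\item[(i)] Distinct axial lines do not overlap. The setwise stabilizer of an axial line $\ell$ through $o$ is $V_\ell\rtimes P_\ell$. Here $V_\ell$ is a $\Q$-vector space acting simply transitively on $\ell$ by translations, and $P_\ell\le P$ acts on $V_\ell$ by $\pm1$.
\item[(ii)] There is $\kappa>0$ with the following property. If every subarc $\omega$ of an arc $I$ lies on the axis of an element with translation length in $(0,\kappa|\omega|]$, then $I$ lies in an axial line.
\item[(iii)] There is a finite set $\cQ$ of finite subgroups of $G$ such that the stabilizer of any arc not contained in an axial line is $H$-conjugate to some $Q\in\cQ$. The fixed set of $Q\in\cQ$ is $C_H(Q)o$.
\item[(iv)] For each $Q\in\cQ$ one can choose uncountably many rays from $o$ fixed by $Q$, the \emph{rays of type $Q$}, with the following property. If $\xi,\xi'$ are chosen rays, $\xi$ has type $Q$, and $h\xi$ overlaps $\xi'$, then $\xi=\xi'$ and $h\in Q$.
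\end{itemize}
\end{lemma}

\begin{proof}
(i) By (F2), overlapping axial lines coincide, and the stabilizer of the line of $u$ is $E(u)\cap H$. Choose $v$ generating a normal cyclic subgroup of bounded index in $E(u)$. Then $\tau(v)=o(\lambda)$. The powers $v^n\in H$ with $n$ divisible by every standard integer form a $\Q$-vector space, which induces all translations of $\ell$. Let $V_\ell$ be a complement to the kernel of its action.

(ii) Take $\kappa=1/(4C_0)$ and nested subarcs $I=\omega_0\supset\omega_1\supset\cdots$, each half as long as the previous one. By (F2) the corresponding elements lie in one group $E(g)$. Their translation lengths in $Y$ tend to $0$, so $E(g)$ contains a loxodromic $u$ with $\tau(u)=o(\lambda)$.

(iii) Let $F$ be the stabilizer of such an arc. By (F1) its elements are elliptic, and acylindricity then bounds $|F|$. By tameness, $F=uF_0u^{-1}$ for one of finitely many subgroups $F_0\le G$. Moreover $\Fix_{r_0}(F)$ stays close to $uC_M(F_0)$. So we may take $u\in H$, and the fixed set of $F_0$ in $Y$ is $C_H(F_0)o$.

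The group $Z=C_G(F_0)$ is unbounded. It is not virtually cyclic, since otherwise the fixed set would be an axial line. So it is non-elementary \cite[Theorem 1.1]{Os16}. Choose a loxodromic $a\in Z$. The finite group $\bigcap_{z\in Z}zE_0(a)z^{-1}$ contains $F_0$ and is normalized by $Z$. It therefore fixes $C_H(F_0)o$, and so equals $F_0$. Let $\cQ$ consist of those groups $F_0$ in our finite list which have a non-elementary centralizer and equal such an intersection.

(iv) For $Q\in\cQ$, we can now choose loxodromic elements $a_1,\dots,a_k\in C_G(Q)$, with $k\ge2$, such that the $E(a_j)$ are distinct, each $a_j$ centralizes $E_0(a_j)$, and $\bigcap_jE_0(a_j)=Q$. Let $n=\lfloor\lambda^{1/6}\rfloor$. For each $Q$, form $n$ words, each a product of $n^3$ powers of $a_1,\dots,a_k,a_1,\dots$ in cyclic order. Choose the exponents so that the lengths of all these powers, over all words and all $Q$, lie between $n^4$ and $O(n^5)$ and differ pairwise by at least $n/2$. Each word stays within bounded distance of a geodesic of length at least $n^7/2$. So it defines a ray in $Y$, fixed by $Q$. There are uncountably many such words for each $Q$.

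If $h\xi$ overlaps $\xi'$, then $h$ carries infinitely many consecutive powers of one word close to the other word. By (F2), $h$ carries the axis of each of these powers to the axis of a power in the other word. Consecutive powers have distinct axes, so their endpoints match up to bounded error. Comparing lengths, each power is matched with itself. Thus $\xi=\xi'$, and $h$ preserves several distinct axes together with their orientations.

Hence $h$ has finite order, and $g^{-1}hg\in E_0(a_j)$ whenever $g$ is the prefix preceding one of these powers of $a_j$. As $a_j$ centralizes $E_0(a_j)$, the element $g^{-1}hg$ does not change from one prefix to the next. So it lies in $Q$. Since $g$ centralizes $Q$, we get $h\in Q$.
\end{proof}

From now on \emph{ray} means one of these chosen rays.

\section{A group built from pieces}\label{Pieces}

\subsection{Components}

Let $D$ be the abstract disjoint union of finitely many arcs of $Y$. A \emph{system} on $D$ is a finite set $\Phi$ of isometries between subarcs of $D$, each induced by a specified element of $H$. Orbits are defined using the restrictions of the maps in $\Phi^{\pm1}$ to the interiors of their domains. The following is Imanishi's theorem \cite[Theorem 3.1]{GLP}, with the twisted families cut at their midpoints.

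\begin{fact}\label{Ima}
One can cut $D$, at finitely many points with finite orbits, into arcs called \emph{cells}. The cells fall into families such that the union of the open cells of each family is invariant. Each family is of one of two kinds.
\begin{itemize}
\item \emph{Dense}: every orbit in this union is dense in it.
\item \emph{Finite}: a map of $\Phi^{\pm1}$ whose domain meets the interior of a cell of the family maps that whole cell onto another such cell. Any two cells of the family are related by a composition of these maps, and no composition reverses a cell.
\end{itemize}
\end{fact}

An arc is \emph{minimal} if it carries a system in which every interior point has a dense orbit.

\begin{lemma}\label{Min}
Let $J$ be a subarc of a cell of a dense family. Every point of $J$ has a neighbourhood in $J$ which some composition carries into any prescribed subarc of $J$. Moreover $J$ is minimal, for a system consisting of compositions of maps in $\Phi^{\pm1}$. In particular, subarcs of minimal arcs are minimal.
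\end{lemma}

\begin{proof}
We prove the first claim for all points of all cells of the family. For interior points it follows from density. At an endpoint, the one-sided germ of the cell has an infinite orbit, since otherwise nearby points would have finite orbits. So some composition carries the germ to an interior point of a cell.

Cover each cell by the relative interiors of finitely many subarcs, each carried into $J$ by a composition $w_i$. Add $J$ itself to the list, with the identity map. The maps $w_j\varphi w_i^{-1}$, for $\varphi\in\Phi\cup\{\mathrm{id}\}$, form a system on $J$ with the same orbits on its interior.
\end{proof}

For a minimal arc $J$, let $S_J$ be generated by the $h\in H$ such that $hJ$ overlaps $J$. We call the subtree $C_J=S_JJ$ a \emph{component}. If $hC_J$ overlaps $C_J$, then $h\in S_J$. So $S_J$ is the setwise stabilizer of $C_J$.

By Lemma \ref{Min}, $J$ is covered by a chain of overlapping translates of any subarc $J_0$. Hence $C_{J_0}=C_J$. It follows that distinct components do not overlap, and that any two arcs in a component have overlapping translates. Axial lines are components, as one sees by using two short incommensurable translations.

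\begin{lemma}\label{Index}
Let $C=C_J$ be a component which is not an axial line, with stabilizer $S$. All arcs of $C$ have the same finite stabilizer $N$. Let $\Phi$ be a system witnessing that $J$ is minimal, and let $S_1$ be generated by $N$ and the elements defining $\Phi$. Then $S_1$ has finite index in $S$, and $C=S_1J$.
\end{lemma}

\begin{proof}
The stabilizers of subarcs of $J$ have bounded order. Let $N$ be a largest one. By Lemma \ref{Min}, each point of $J$ has a neighbourhood whose stabilizer has order $|N|$. By connectedness, $N$ is the stabilizer of every subarc of $J$. The generators of $S$ then normalize $N$, which gives the first claim.

For a subarc $\omega\subset J$, let $\cC(\omega)=\{S_1h:h\in H,\ h\omega\subset J\}$. This set grows as $\omega$ shrinks, and $\cC(h\omega)=\cC(\omega)h^{-1}$ whenever $h\omega\subset J$. We claim that its size is bounded.

Let $X$ be the finite set of endpoints of $J$ and of the domains of $\Phi^{\pm1}$. Every subarc has an $S_1$-translate in $J$ which meets $X$. Otherwise every composition defined at its midpoint would be defined on the whole subarc, and the orbit of the midpoint would not be dense. So each coset in $\cC(\omega)$ has a representative $h$ such that $h\omega\subset J$ meets $X$.

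Suppose $|\cC(\omega)|$ exceeds a suitable constant depending on $|X|$ and $\kappa$. Then two of these arcs $h\omega$ and $h'\omega$ have the same orientation and are offset by at most $\kappa|\omega|$. The offset is nonzero, since otherwise $h'h^{-1}\in N$. So $\omega$ lies on the axis of $h^{-1}h'$, whose translation length is at most $\kappa|\omega|$. The same holds for every subarc of $\omega$. This contradicts Lemma \ref{Cone}(ii) and proves the claim.

As for $N$, it follows that $\cC(\omega)$ is one finite set $\cC$ for all sufficiently short $\omega$. The generators of $S$ permute $\cC$, and $S_1\in\cC$. So $S_1s\in\cC$ for all $s\in S$, which gives both remaining claims.
\end{proof}

We use the following case of \cite[Main Theorem]{Gu}, in its relative version \cite[Theorem 5.1]{Gu}. Let a finitely generated group act minimally and nontrivially on an $\mathbb R$-tree with trivial arc stabilizers. Suppose it is freely indecomposable relative to a finite family of elliptic subgroups. Then the tree is a graph of actions, whose vertex actions are simplicial, or actions on lines with dense orbits, or dual to arational measured foliations on compact $2$-orbifolds.

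\begin{lemma}\label{Types}
In the situation of Lemma \ref{Index}, one of the following holds.
\begin{itemize}
\item \emph{Free type}: $S/N$ is the free product of a free group and of representatives of the conjugacy classes of nontrivial point stabilizers.
\item \emph{Surface type}: the action of $S/N$ on $C$ is dual to an arational measured foliation on a compact $2$-orbifold $\Sigma$ without mirrors.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\bar S=S/N$ is finitely generated and has trivial arc stabilizers. Take $n$ points in distinct orbits with nontrivial stabilizers. Let $\bar S=\bar S_1*\dots*\bar S_k*F$ be a Grushko decomposition relative to these stabilizers.

Suppose that some $\bar S_i$ is not elliptic, and apply the quoted theorem to it. A nondegenerate simplicial vertex action would give a relative free splitting. A line with dense orbits is excluded by Lemma \ref{Cone}(ii). So there is an orbifold vertex action. The first return map to a transversal is a system with an infinite orbit, defined by elements of the vertex group. By Lemmas \ref{Min} and \ref{Index}, the vertex tree is $C$ and the vertex group has finite index in $\bar S$. Hence $\bar S_i=\bar S$, and $C$ is of surface type. There is no mirror: a transverse one would fix an arc, and one contained in a leaf would cut $C$ into two halves which no translate of a transversal joins.

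Otherwise, for every choice of points, all the $\bar S_i$ are elliptic. The $n$ chosen stabilizers are then conjugate to distinct factors, so $n$ is at most the rank of $\bar S$. Taking $n$ maximal gives the free type.
\end{proof}

Let $C$ be of surface type. The point stabilizers $S_y$ are finite or virtually cyclic, and only finitely many orbits of points, the \emph{singular} ones, have $S_y\ne N$. Call an automorphism of $S$ \emph{modular} if it fixes $N$ pointwise and acts on each $S_y$ as conjugation by an element of $S$.

There are finitely many extensions of $S/N$ by $N$, and each $\mathrm{Out}(S_y)$ is finite. So, among the automorphisms of $S/N$ induced by homeomorphisms of $\Sigma$, those which lift to modular automorphisms form a subgroup of finite index.

\begin{lemma}\label{Mod}
If $o\in C$, there are modular automorphisms $\alpha_n$ such that $|\alpha_n(s)|\to0$ for every $s\in S$.
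\end{lemma}

\begin{proof}
The shortening lemma for surfaces gives automorphisms $\psi_n$ of $S/N$ with this property, induced by homeomorphisms. See \cite[Proposition 5.2]{RS}, and \cite[Section 4.2]{RW} for orbifolds. (Cutting $\Sigma$ into rectangles along shorter and shorter transversals gives cell structures of bounded complexity whose edges have measure tending to $0$, and infinitely many of these are isomorphic.) After passing to a subsequence, the $\psi_n\psi_1^{-1}$ lift to modular automorphisms.
\end{proof}

\subsection{The group $K$}

A subgroup $A\le H$ is \emph{convex} if $P\le A$ and $Ao$ is a subtree. In that case $hAo\cap Ao\neq\emptyset$ implies $h\in A$. An \emph{$A$-arc} is an arc $[go,g'o]$ with $g^{-1}g'\in A$.

A family of arcs \emph{generates} a convex subgroup. It consists of $P$ and of the $h$ such that $[o,ho]$ is covered by finitely many translates of arcs in the family. Let $K_{\min}$ be generated by the minimal arcs, and let $K$ be generated by the minimal arcs together with the subarcs of rays.

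Call the components and the translates of rays \emph{tiles}. Distinct tiles do not overlap. So the incidence graph between the points of $Ko$ and the tiles inside $Ko$ is a simplicial tree, on which $K$ acts transitively on points. Choose in each orbit a tile $C\ni o$, with stabilizer $S$. Choose representatives $y$ of the $S$-orbits of points of $C$, including $o$, and elements $t_y$ with $t_yo=y$ and $t_o=1$. By Bass--Serre theory, $K$ is obtained from $P$ by adding the groups $S$ and the elements $t_y$. The only relations identify $t_y^{-1}S_yt_y$ with its image in $P$.

If $C$ is not axial, Lemma \ref{Cone}(iii) lets us arrange that $S_o=N\in\cQ$, and that all $t_y$ centralize $N$. A \emph{letter of type $Q$} is a generator whose only relations say that it commutes with $Q$. Each $t_y$ with $y\ne o$ and $S_y=N$ is a letter.

If $C$ has free type, the relations eliminate the remaining groups $S_y$, and the corresponding $t_y$ become letters. Lifts of a basis of the free factor also become letters, once they are multiplied by elements of $P$ so as to centralize $N$. Therefore $K$ is the amalgam over $P$ of the groups generated by $P$ and one of the following \emph{pieces}:
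\begin{itemize}
\item a letter;
\item the space $V_\ell$, for one axial line $\ell$ from each orbit;
\item a \emph{surface piece}, consisting of $S$ and the $t_y$ with $y$ singular, for one component from each orbit of surface type.
\end{itemize}
Every ray of type $Q$ supplies arbitrarily short letters of type $Q$.

A \emph{block} consists of finitely many letters and surface pieces, together with finite-dimensional subspaces $W_\ell\le V_\ell$, almost all zero. Blocks are \emph{independent} if they have no letter or surface piece in common and their subspaces are linearly independent. A finite tuple $k$ in $K$ lies in $\langle P,\bb\rangle$ for some block $\bb$. We can take $\bb$ from the orbits of tiles crossed by the segments $[o,k_io]$.

\begin{lemma}\label{Shrink}
Let $\bb,\bb'$ be independent blocks, $k$ a finite tuple in $\langle P,\bb\rangle$, and $\varepsilon>0$. Some automorphism $\alpha$ of $K$ fixes $\langle P,\bb'\rangle$ pointwise and satisfies $|\alpha(k)|<\varepsilon$.
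\end{lemma}

\begin{proof}
It suffices to make finitely many generators from $\bb$ short. Exchange its letters with short unused letters of the same types. Multiply each $W_\ell$ by a small rational number, fixing a complement which contains $W'_\ell$.

On a surface piece use $\alpha_n$ from Lemma \ref{Mod}. If $\alpha_n$ acts on $S_y$ as conjugation by $g_y$, send $t_y$ to $g_yt_y$. This defines an automorphism. For $s\in S_y\setminus N$, the point $g_yy$ is the only fixed point of $\alpha_n(s)$ in $C$. So $|g_yt_y|=|\alpha_n(s)|/2\to0$.
\end{proof}

\section{Some elementary subgroups}\label{Elem}

Call a factorization $z=z_1\cdots z_n$ \emph{reduced} if $|z|=\sum|z_i|$.

\begin{lemma}\label{Glue}
Let $Z\subset H$ contain $P$, and be closed under inversion, under multiplication by $P$, and under taking factors of reduced factorizations. Let $\theta:Z\to H$ preserve lengths, fix $P$, and respect these three operations. Then $\theta$ extends to a homomorphism on $\langle Z\rangle$ which does not increase lengths. If $\theta$ is injective, the extension preserves lengths.
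\end{lemma}

\begin{proof}
Every element of $\langle Z\rangle$ is a reduced product of elements of $Z$, and any two such factorizations have a common refinement. So $\theta$ extends, respecting inverses and reduced products. For any $g,h$ there are reduced factorizations $g=g_1k$, $h=k^{-1}h_1$ and $gh=g_1h_1$. Hence the extension is a homomorphism.

Suppose $z_1z_2$ is reduced but $\theta(z_1)\theta(z_2)$ is not. Then there are a terminal factor $k$ of $z_1$ and an initial factor $k'$ of $z_2$, of the same positive length, with $\theta(k')=\theta(k^{-1}p)$ for some $p\in P$. This contradicts injectivity. As local geodesics in $Y$ are geodesics, the last claim follows.
\end{proof}

For $A$ convex and $y$ a finite tuple, let $A[y]$ be the convex subgroup generated by the $A$-arcs and the segments $[o,y^io]$ of the entries $y^i$. Let $\cF$ be the set of length-preserving isomorphisms $f:A\to A'$ which fix $K_{\min}$ pointwise, where $A$ and $A'$ have the form $K_{\min}[w]$ for finite tuples $w$.

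Fix $f\in\cF$, with $A=K_{\min}[w]$, and a finite tuple $y$ in $H$. Entries of $y$ that lie in $P$ will be left unchanged, so we discard them. Let $D$ be the disjoint union of the segments $[o,y^io]$. For $s\in D$ choose $y_s$ with $y_so=s$, taking $1$ and $y^i$ at the ends. For $s,t$ on the same segment put $c(s,t)=y_s^{-1}y_t$. Let $A^\flat\subset A$ be the analogous set of elements for the segments of $w$.

Introduce unknowns $y'_s$, equal to $1$ at the origins, and put $c'(s,t)=(y'_s)^{-1}y'_t$. The unknowns at the far ends form a tuple $y'$. We write $z'=c'(s,t)$ if $z=c(s,t)$, and $z'=f(z)$ if $z\in A^\flat$.

Let $z=c(s,t)\notin A$, and let $u$ be some $c(s_1,t_1)$ or an element of $A^\flat$. The set
$$\Omega(z,u)=\{(p,q)\in P^2:z=puq\}$$
is finite by Lemma \ref{Cone}(iii), and it is empty if $u\in A$. By saturation there is $\eta\in(0,|z|)$ such that every solution of $z=puq$ with $|p|+|q|\le\eta$ lies in $\Omega(z,u)$. Let $\Delta$ be the following set of conditions, where (c) and (d) range over all such pairs $(z,u)$:
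\begin{itemize}
\item[(a)] $|c'(s,t)|=|c(s,t)|$;
\item[(b)] $c'(s,t)=f(c(s,t))$ if $c(s,t)\in A$;
\item[(c)] $z'=pu'q$ for all $(p,q)\in\Omega(z,u)$;
\item[(d)] every solution of $z'=pu'q$ with $\|p\|+\|q\|\le\eta\lambda$ lies in $\Omega(z,u)$.
\end{itemize}
These are expressed by at most $2^{\aleph_0}$ internal formulas.

\begin{lemma}\label{Realize}
Every solution of $\Delta$ gives an extension $A[y]\to A'[y']$ of $f$ in $\cF$ which sends $y$ to $y'$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of $A$ and the sets $Pc(s,t)P$. By (b) and (c), we may define $\theta$ on $Z$ by $\theta|_A=f$ and $\theta(pc(s,t)q)=pc'(s,t)q$. By Lemma \ref{Glue} it suffices to show that $\theta$ is injective. It is injective on $A$, and by (d) it is injective on $Z\setminus A$. It remains to exclude $c(s,t)\notin A$ with $c'(s,t)\in A'$.

In that case, subdividing $[s,t]$, we may assume that $c'(s,t)\in Pf(A^\flat)P$, or that the arc $[y'_so,y'_to]$ is minimal. The first possibility contradicts (d). In the second, each map of the system on that arc gives a relation $c'(r_1,r_2)\in Pc'(r_3,r_4)P$. The same relation holds for $c$: by (b) if both elements lie in $A$, and by (d) otherwise. So $[s,t]$ is minimal, and $c(s,t)\in K_{\min}\le A$. This is a contradiction.
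\end{proof}

\begin{lemma}\label{Approx}
Every finite $\Delta_0\subset\Delta$ has a solution in a convex subgroup generated by the $A'$-arcs and finitely many subarcs of rays.
\end{lemma}

\begin{proof}
Enlarge $\Delta_0$ so that it contains (c) for a pair whenever it contains (d). Let $\Phi$ consist of the identity maps of the arcs $[s,t]$ in the conditions (b) of $\Delta_0$, and of the maps $[s_1,t_1]\to[s,t]$ induced by the elements $y_spy_{s_1}^{-1}$ in its conditions (c). Apply Fact \ref{Ima}, and call a cell \emph{free} if it is not an $A$-arc. By Lemma \ref{Min}, the free cells make up a set of finite families. For $s,t$ in a cell which is not free, put $c'(s,t)=f(c(s,t))$.

In each family of free cells choose a cell $I$. Its stabilizer is $vQv^{-1}$ for some $v\in H$ and $Q\in\cQ$. For $r\in I$ choose $v_r\in vC_H(Q)$ with $v_ro=r$.

Next choose a ray of type $Q$ which contains no $A'$-arc, with different rays for different families. This is possible: rays contain no minimal arc, and each of the finitely many segments generating $A'$ over $K_{\min}$ overlaps translates of only countably many rays. Choose $x_r\in C_H(Q)$ so that $r\mapsto x_ro$ embeds $I$ isometrically in the ray.

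Let $k\in H$ induce a composition of maps of $\Phi^{\pm1}$ carrying $I$ to a cell of the family. For $s=kr$ put $\pi(s)=y_s^{-1}kv_r\in P$. If $s=kr$ and $t=kr_1$, then
$$c(s,t)=\pi(s)\,v_r^{-1}v_{r_1}\,\pi(t)^{-1},\qquad\text{and we put}\qquad c'(s,t)=\pi(s)\,x_r^{-1}x_{r_1}\,\pi(t)^{-1}.$$
Another choice of $k$ multiplies $\pi(s)$ and $\pi(t)$ on the right by the same element of $Q$. This does not change $c'(s,t)$. Extend $c'$ to all pairs by the rule $c'(s,t)c'(t,r)=c'(s,r)$. This defines the $y'_s$.

The arcs in the conditions (b) of $\Delta_0$ meet the interior of no free cell, so these conditions hold. For $h$ defining a map of $\Phi$, and $s,t$ in its domain, we have
$$c'(hs,ht)=(y_{hs}^{-1}hy_s)\,c'(s,t)\,(y_{ht}^{-1}hy_t)^{-1}.$$
It is enough to check this when $s,t$ lie in one cell and $hs,ht$ lie in one cell. For free cells it holds by construction. For the others it follows by applying $f$ to the same identity for $c$. This gives the conditions (c) of $\Delta_0$.

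Let $B'$ be generated by the $A'$-arcs and the chosen subarcs of rays. By Lemmas \ref{Cone}(iv) and \ref{Glue}, there is a homomorphism $e:B'\to H$ which does not increase lengths, equals $f^{-1}$ on $A'$, and sends $x_r^{-1}x_{r_1}$ to $v_r^{-1}v_{r_1}$. It sends $c'(s,t)$ to $c(s,t)$. Thus $|c'(s,t)|\ge|c(s,t)|$. The reverse inequality holds by construction, so (a) holds.

For (d), suppose $z'=pu'q$ with $|p|+|q|\le\eta<|z'|$. Then the segments $[o,z'o]$ and $p[o,u'o]$ meet, so $p,q\in B'$. Applying $e$, we get $(p_0,q_0):=(e(p),e(q))\in\Omega(z,u)$. By (c), $z'=p_0u'q_0$. Hence $g=p_0^{-1}p$ sends a point of $[o,u'o]$ to a point of the same segment. Now $e(g)=1$, and the map $B'o\to Y$ induced by $e$ is injective on this segment. So $g$ fixes a point, and is therefore conjugate in $B'$ into $P$. As $e$ is the identity on $P$, we get $g=1$. Thus $(p,q)=(p_0,q_0)$.
\end{proof}

We call the tuples $y'$ constructed in this proof \emph{approximations} of $y$. By saturation and the last two lemmas, $\cF$ is a back-and-forth system. Its maps preserve the new relations, since these hold only of tuples from $P$. Therefore
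\begin{equation}\label{BF}
\text{every map in $\cF$ preserves all formulas, interpreted in $H$.}
\end{equation}

Let $M_b$ be the subgroup of elements of $M$ of finite length.

\begin{theorem}\label{Elementary}
We have $M_b\prec M$. For every infinite $\lambda$ we have $P\prec K\prec H\prec M$.
\end{theorem}

\begin{proof}
We show by induction that every formula is absolute between $M$ and the groups $H$ and $K$, for all $\lambda$ at once. Only quantifiers over the group need attention. Assume the claim for $\varphi(x,y)$.

First let $k\in K$ and $y\in H$ satisfy $\varphi(k,y)$. Form $\Delta$ for the identity map of $K_{\min}[k]$. By Lemma \ref{Realize} and \eqref{BF}, all solutions of $\Delta$ satisfy $\varphi(k,y')$. By saturation, so do all solutions of some finite $\Delta_0$. Lemma \ref{Approx} then gives a witness $y'\in K$.

Now let $c\in M$ satisfy $\exists y\,\varphi(c,y)$, and take a shortest witness $y$. We claim that $\|y\|=O(1+\|c\|)$. If not, use the scale $\lambda=\|y\|$, for which $c\in P$. By the previous paragraph there is a witness $y'\in K$. By Lemma \ref{Shrink}, an automorphism $\alpha$ of $K$ over $P$ has $|\alpha(y')|<1/2$. Since $\varphi$ is absolute for $K$, the element $\alpha(y')$ is a witness. It is shorter than $y$, a contradiction.

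The claim shows that $\exists y\,\varphi$ is absolute for $H$, and the first step then shows that it is absolute for $K$. The claim also gives $P\prec M$ and $M_b\prec M$, by the Tarski--Vaught test.
\end{proof}

\begin{lemma}\label{Overlap}
Let $E$ be an equivalence relation definable over $G$ on a definable set.
\begin{itemize}
\item[(i)] If every class meeting $K$ meets $P$, then every class meeting $H$ meets $P$.
\item[(ii)] Let $z,\tilde z$ be equivalent tuples in $H$. Suppose that no translate of a segment $[o,z^io]$ overlaps a segment $[o,\tilde z^jo]$. Then their class meets $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Form $\Delta$ for the identity map of $K_{\min}$, with $y=z$ in (i) and $y=(z,\tilde z)$ in (ii). As above, a formula true of $y$ holds of the approximations once $\Delta_0$ is large enough. These approximations lie in $K$.

We claim that the approximations $z'$ are equivalent to tuples of arbitrarily small length. In (i) this is the hypothesis. In (ii), the segments of $z$ and $\tilde z$ overlap no common orbit of components, and no family of free cells meets both. So $z'$ and $\tilde z'$ cross disjoint orbits of tiles, and lie in independent blocks over $P$. By Lemma \ref{Shrink} we can shrink $\tilde z'$ while fixing $z'$. This proves the claim.

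By saturation, some solution of $\Delta$ has $z'$ equivalent to a tuple $u$ in $P$. The map of Lemma \ref{Realize} is elementary and fixes $u$. So $z$ is equivalent to $u$.
\end{proof}

\section{Symmetric imaginaries}\label{Sym}

We first show that blocks have many copies.

\begin{lemma}\label{Copies}
Each surface piece is isomorphic over $P$ to infinitely many others.
\end{lemma}

\begin{proof}
Let the piece come from $C$, $S$, $\Sigma$ and the measured lamination $\cL$. We use standard facts on measured laminations \cite{FLP}, applied if necessary in an orientable surface covering $\Sigma$. For modular $\alpha$, the translation length of $\alpha(g)$ in $C$, as a function of $g$, is the length function of a measured lamination. Let $\mathcal O$ be the closure of this set of laminations.

The mapping class group of $\Sigma$ is infinite by Lemma \ref{Mod}. So there is a two-sided simple closed curve $\delta$ whose Dehn twist has infinite order. A power $T_\delta$ of the twist lifts to a modular automorphism.

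Suppose $\alpha$ makes a fixed generating set of $S$ shorter than $\eta$. Then the translation length of $\alpha T_\delta^m(g)$ is a constant multiple of $m\,i(\alpha\delta,\cL)\,i(\delta,g)$, up to an error $O_g(\eta)$. By Lemma \ref{Mod}, $\mathcal O$ therefore contains every positive multiple of $\delta$. The same applies to the curves $\alpha_n\delta$. Since $i(\alpha_n\delta,\cL)\to0$ and $\cL$ is arational, a projective limit $\cL'$ of these curves has the same support as $\cL$. Hence $s\cL'\in\mathcal O$ for all $s>0$.

If $g\in S$ is hyperbolic in $C$, every root of $g$ in $M$ preserves the axis of $g$, and so lies in $S$. There are finitely many such roots of each exponent. Now conjugate the maps $\alpha$ so that the generators stay bounded, and use saturation. For each $s$ we obtain an embedding $\rho:S\to H$ such that:
\begin{itemize}
\item its length function is that of $s\cL'$;
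\item on each $S_y$ it agrees with conjugation by an element of $M$;
\item $\rho(S)$ contains all roots of its hyperbolic elements.
\end{itemize}

The minimal subtree of $\rho(S)$ is dual to $s\cL'$, so it is covered by chains of overlapping translates of a transversal. By Lemmas \ref{Min} and \ref{Index} it is a component, and $\rho(S)$ has finite index in its stabilizer $S'$. The hyperbolic elements of $S'$ generate it and have powers in $\rho(S)$. So $S'=\rho(S)$.

The embeddings in $P$ of corresponding point stabilizers are conjugate in $M$. By Theorem \ref{Elementary} they are conjugate in $P$. So the two pieces are isomorphic over $P$. Finally, a component has only countably many translation lengths. Hence the values $s>0$ give uncountably many orbits of components.
\end{proof}

Fix a nonempty block $\bb$, with subspaces $W_\ell$. For each odd prime $p$ and each $i\in\F_p$, choose a copy $\bb_{p,i}$, the image of $\bb$ under an automorphism of $K$ over $P$. Take the copies jointly independent. Leave unused infinitely many letters and surface pieces of each kind, and an infinite-dimensional complement in each $V_\ell$.

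Write $w^{p,i}$ for the copies of $w\in W_\ell$. Let $V'_\ell$ be spanned by the differences $w^{p,i}-w^{p,j}$. Let $V^0_\ell$ be spanned by the sums $\sum_iw^{p,i}$ and the unused complement, so that $V_\ell=V^0_\ell\oplus V'_\ell$. Let $B$ be generated by $P$, the $V_\ell^0$, and the unused letters and surface pieces. The affine group $\mathrm{Aff}(\F_p)$ acts on $K$. It permutes the $\bb_{p,i}$, and fixes $B$ and all other copies pointwise.

The group $K$ is the fundamental group of a graph of groups with central vertex group $B$ and the following other vertex groups:
\begin{itemize}
\item $Q\times\langle x\rangle$, attached along $Q$, for each letter $x$ of type $Q$ in a copy;
\item $S$, attached along $N$ and along its singular point stabilizers, for each surface piece in a copy;
\item $V_\ell\rtimes P_\ell$, attached along $V^0_\ell\rtimes P_\ell$, whenever $W_\ell\ne0$.
\end{itemize}
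Let $T$ be the Bass--Serre tree and $b$ the vertex fixed by $B$. A \emph{passage} is a segment of length two between translates of $b$. The \emph{paths} of a tuple $z$ are the segments $[b,z^ib]$. We write $L(z)$ for the largest number of passages in one of them.

Each passage has a $K$-invariant \emph{label}. If its middle vertex comes from a letter or a surface piece, the label is that piece. Otherwise the neighbours of the middle vertex form an affine space over $V'_\ell$. The label is then the difference of the two ends, a nonzero vector of $V'_\ell$ up to sign.

The \emph{support} of $z$ consists of the letters and surface pieces that label its paths, together with the span of the vector labels. The tuple $z$ lies in the group generated by $B$ and its support.

\begin{lemma}\label{Support}
For finite tuples $z,\tilde z$ in $K$, some automorphism $\alpha$ of $K$ fixes $P$ and $z$, and has the following properties: $L(\alpha\tilde z)\le L(\tilde z)$, and the support of $\alpha\tilde z$ lies in the intersection of the two supports. In particular $B\prec K$.
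\end{lemma}

\begin{proof}
Write $z$ and $\tilde z$ in normal form, and fix the support of $z$ and the finitely many elements of $B$ that occur. Exchange the other letters and surface pieces in the support of $\tilde z$ with fresh ones in $B$. In each vector part of the support of $\tilde z$, send a complement of the intersection to a fresh subspace of $V_\ell^0$. Taking $z$ in $B$ gives the Tarski--Vaught test.
\end{proof}

The next lemma lets us apply Sections \ref{Geo}--\ref{Elem} with $K$ in the role of $G$.

\begin{lemma}\label{Ktame}
The group $K$ is tame for the generating set $\{k:L(k)\le1\}$, and its structure is a bounded expansion.
\end{lemma}

\begin{proof}
The Cayley graph is equivariantly quasi-isometric to the unbounded tree $T$. The group $K$ is not virtually cyclic, and the new relations live in $P\le B$.

We claim that the stabilizer of two consecutive passages is conjugate in $K$ into a member of $\cQ$. This is clear unless both passages have vector labels. In that case the stabilizer preserves two distinct axial lines and their orientations. So it fixes both pointwise, and hence fixes an arc contained in no axial line. The claim follows from Lemma \ref{Cone}(iii) and $K\prec H$.

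Thus the action is acylindrical \cite[Lemma 5.2]{MO}. Also, the finite subgroups with large fixed sets are conjugate to finitely many groups $F\le P$. If such an $F$ fixes $kb$, then $k^{-1}Fk\le B$. Since $B\prec K$, some element of $B$ induces the same conjugation on $F$ as $k$ does. So $k\in C_K(F)B$, and the fixed set of $F$ stays close to $C_K(F)b$.
\end{proof}

\begin{proposition}\label{Key}
Let $X$ be a set interpretable over $G$. The following holds for all large primes $p$. If $e\in X(K)$ is definable over $P$ and the blocks $\bb_{p,i}$, and is fixed by $\mathrm{Aff}(\F_p)$, then $e$ has a representative in $B$.
\end{proposition}

\begin{proof}
Let representatives be $k$-tuples. There is $\varepsilon\in(0,1)$ with the following property. If $z,\tilde z$ represent the same element, both minimize $L$, and $L=L(z)\ge1/\varepsilon$, then a path of $z$ and a translate of a path of $\tilde z$ share at least $\varepsilon L$ consecutive passages. Indeed, suppose not. A nonstandard extension of $K$ would then contain two equivalent shortest tuples of infinite length $L$, whose segments have no overlapping translates in the cone at scale $L$. By Lemma \ref{Ktame}, we may apply Lemma \ref{Overlap}(ii) to $K$. It gives a representative of length $o(L)$, which is absurd.

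By Lemma \ref{Support}, the representatives of $e$ have a least support. This support comes from the blocks $\bb_{p,i}$, and it is attained by some $z$ which minimizes $L$. Suppose that it is nonzero. Being canonical, it is invariant under the translations of $\F_p$. So it contains $p$ pieces or a subspace of dimension at least $p-1$, by irreducibility of the cyclotomic polynomial. Thus $L=L(z)\ge(p-1)/k$, which is large. Note that a nontrivial translation fixes no label of $z$, even up to sign, because $p$ is odd.

Put $m=\lfloor\varepsilon L/2\rfloor$. Cut the paths of $z$ into \emph{runs} of $m$ consecutive passages, discarding remainders. There are at most $3k/\varepsilon$ runs. For $\sigma\in\mathrm{Aff}(\F_p)$, the tuple $\sigma z$ is another shortest representative of $e$. So for some run, with label sequence $\beta[1],\dots,\beta[m]$, the sequence $\sigma\beta$ occurs along a path of $z$, forwards or backwards. Record the run, the path, the direction, and the position up to $m/10$. The number $R$ of possible records is bounded in terms of $k$ and $\varepsilon$ alone.

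Take $p>4R+2$, and let $\sigma_i(x)=ix+i^2$ for $1\le i\le2R+1$. Three of these, say $\sigma_i,\sigma_j,\sigma_l$, have the same record. Put $\tau_1=\sigma_i^{-1}\sigma_j$ and $\tau_2=\sigma_i^{-1}\sigma_l$. There are $s_1,s_2$ of absolute value at most $m/10$ such that
$$\tau_1\beta[r]=\beta[r+s_1],\qquad\tau_2\beta[r]=\beta[r+s_2]$$
whenever the indices make sense. Hence $\tau_1\tau_2$ and $\tau_2\tau_1$ agree on the middle label of $\beta$, and their commutator fixes that label.

But $\tau_1$ and $\tau_2$ have distinct unique fixed points in $\F_p$, namely $-(i+j)$ and $-(i+l)$. So their commutator is a nontrivial translation, a contradiction. The support is therefore zero, and $z$ lies in $B$.
\end{proof}

\section{Interpretable fields are bounded}\label{Fields}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Bounded}]
Suppose that the interpretable field $\Bbbk$ is unbounded. Then some element of $\Bbbk(M)$ has a shortest representative of infinite length $\lambda$. We work at this scale. By Lemma \ref{Overlap}(i) there is $a\in\Bbbk(K)\setminus\Bbbk(P)$. Choose a block $\bb$ with a representative of $a$ in $\langle P,\bb\rangle$, and make the construction of Section \ref{Sym}.

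Let $p$ be large, and let $a_i$ be the copy of $a$ corresponding to $\bb_{p,i}$. No $a_i$ lies in $\Bbbk(P)$, so in particular none is zero. The pair $(\sum_ia_i,\prod_ia_i)$ is fixed by $\mathrm{Aff}(\F_p)$. By Proposition \ref{Key} it has a representative in $B$.

Take an odd prime $q\ne p$, and define an automorphism $\gamma$ of $K$ as follows. It exchanges the letters and surface pieces of $\bb_{p,1}$ with those of $\bb_{q,1}$. For $w\in W_\ell$ it acts by
$$w^{p,1}\mapsto w^{p,1}+w^{q,1},\qquad w^{p,2}\mapsto w^{p,2}-w^{q,1}.$$
It fixes all other generators. Then $\gamma$ fixes $B$ pointwise, and it fixes $a_i$ for $i\ne1,2$. So it fixes $a_1+a_2$ and $a_1a_2$. Hence $\gamma(a_1)=a_i$ for some $i\in\{1,2\}$.

The blocks $\gamma(\bb_{p,1})$ and $\bb_{p,i}$ are independent, and $a_i$ has a representative over $P$ in each of them. By Lemma \ref{Shrink}, $a_i$ has representatives of arbitrarily small length. By saturation it has one in $P$. This is a contradiction.
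\end{proof}

\begin{proof}[Proof of Theorem \ref{Abelian}]
Let $h$ be such a map. At any scale, choose a letter $x\in K$ and an element $a$ of the abelian group, taken in $K$, with $h(a)=x$. Choose a block containing $x$ and supporting $a$, and define $a_i$ as above. For large $p$, Proposition \ref{Key} shows that $\sum_ia_i$ has a representative in $B$. Exchange the letters and surface pieces of $\bb_{p,1}$ with those of $\bb_{q,1}$, fixing all other generators. This fixes the sum and every $a_i$ with $i\ne1$, so it fixes $a_1$. But it moves the letter $h(a_1)$.
\end{proof}

To deduce Theorem \ref{Main} we must identify the structure induced on balls.

\begin{lemma}\label{Reduce}
Let $\cA=X\cup G_1\cup\dots\cup G_m$, where $X$ is finite and the $G_i$ are subgroups. Suppose that $(G,\cA)$ is tame or has finite diameter. Consider a bounded expansion of $G$ with predicates for the $G_i$. Let $\cN$ be a structure definable in it, whose sorts are the $G_i$ and the new sorts. Suppose that:
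\begin{itemize}
\item[(a)] the other new relations are relations of $\cN$;
\item[(b)] for each word $w$ in constants from $X$ and variables ranging over the $G_i$, the relation $w=1$ is definable in $\cN$.
\end{itemize}
Then every field interpretable in the expansion is interpretable in $\cN$.
\end{lemma}

\begin{proof}
By Theorem \ref{Bounded} the field has representatives in a ball. A ball is a finite union of products of sets $G_i$ and constants. So it suffices to show that a relation on $\cN$ which is definable in the expansion is definable in $\cN$.

Let ${}^*\cN$ be the nonstandard extension of $\cN$. The group $M_b$ is generated by $X$ and the ${}^*G_i$. By (a) and (b), every automorphism of ${}^*\cN$ over $\cN$ extends to an automorphism of $M_b$ over $G$. Since $M_b\prec M$, it preserves our relation. By saturation and homogeneity, the relation is definable in $\cN$.
\end{proof}

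The study of groups in two orthogonal sorts is delicate \cite{BM}, but for fields a counting argument suffices.

\begin{lemma}\label{Union}
An infinite field interpretable in the disjoint union of two structures $\cN_1,\cN_2$ is interpretable in one of them.
\end{lemma}

\begin{proof}
Every definable relation is a finite union of \emph{rectangles}, that is, of products of a set definable in $\cN_1$ with one definable in $\cN_2$. Let $h:X_1\times X_2\to\Bbbk$ be a definable surjection, with $X_i$ definable in $\cN_i$.

The maps $h(x_1,\cdot)$ induce only finitely many equivalence relations on $X_2$. If they all have finite image, we may replace $X_2$ by a finite set, and $\Bbbk$ is interpretable in $\cN_1$. So, by symmetry, we may assume that there are infinite sets $Y_1=h(X_1,x_2^0)$ and $Y_2=h(x_1^0,X_2)$. Since nonzero polynomials do not vanish on products of infinite sets, for each $n$ there are $u_1,\dots,u_n\in Y_1$ and $v_1,\dots,v_n\in Y_2$ such that the $n!$ sums
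$$e_\sigma=\sum_iu_iv_{\sigma(i)},\qquad\sigma\in\mathrm{Sym}(n),$$
are distinct.

Write equality, addition and multiplication, on representatives, as unions of at most $C$ rectangles each. Using choice functions for the rectangles, we can compute each operation coordinatewise in one of $C$ ways. Summing in the order of the $u_i$ gives a representative of $e_\sigma$ whose first coordinate lies in a set of size $C^{2n}$ independent of $\sigma$. Summing in the order of the $v_i$ gives another representative, whose second coordinate lies in such a set.

The first coordinate of one representative and the second coordinate of another determine the element, once we know a rectangle of equality containing the pair. Hence $n!\le C^{4n+1}$, which fails for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Finitely generated virtually abelian groups are interpretable in $(\Z,+)$, which interprets no infinite field \cite{HP}. This disposes of the virtually cyclic groups in all four parts.

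(i) For a finite generating set, bounded interpretable sets are finite. Apply Theorem \ref{Bounded}.

(iii) Take $\cA=A\cup B$, and let $\cN$ be the disjoint union of $A$ and $B$. Condition (b) of Lemma \ref{Reduce} follows from the normal form theorem. Conclude with Lemma \ref{Union}.

(iv) The action on the relative Cayley graph is acylindrical \cite[Proposition 5.2]{Os16}. The group has a finite relative presentation with linear relative Dehn function \cite{Os06}. So a trivial word of given length bounds a diagram of one of finitely many combinatorial types. Hence $w=1$ is a finite disjunction of finite systems of equations in the $G_i$. Apply Lemmas \ref{Reduce} and \ref{Union}.

(ii) For a set $\Lambda$ of vertices of the defining graph, write $A_\Lambda$ for the subgroup it generates. For a family of vertex sets closed under subsets, consider the structure whose sorts are the corresponding groups $A_\Lambda$, with their inclusion maps. Suppose that $\Lambda$ is a maximal member with at least two vertices. We show that a field interpretable in this structure remains interpretable when the sort $A_\Lambda$ is removed. At the end only disjoint copies of $\Z$ remain, and we are done.

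Let $G=A_\Lambda$, and let $\cA$ be the union of the $A_{\Lambda'}$ for $\Lambda'\subsetneq\Lambda$. The Cayley graph is hyperbolic and the action is acylindrical; see \cite[Sections 8 and 14]{BHS} and \cite{BR}. As $G$ is torsion-free and not virtually cyclic, $(G,\cA)$ is tame or has finite diameter. Our structure is a bounded expansion of $G$. It remains to check condition (b) of Lemma \ref{Reduce}.

Suppose that $g_1\cdots g_n=1$, with $g_i\in A_{\Lambda_i}$ and $\Lambda_i\subsetneq\Lambda$. Take a disc diagram for reduced words representing the $g_i$. Its dual curves pair letters from different words, and crossing curves carry adjacent vertices. Sorting the letters of each word by their destination, we obtain elements $g_{ij}\in A_{\Lambda_{ij}}$, with $\Lambda_{ij}=\Lambda_{ji}\subset\Lambda_i\cap\Lambda_j$, such that:
\begin{itemize}
\item $g_i=g_{i,i-1}\,g_{i,i-2}\cdots g_{i,i+1}$, with indices taken modulo $n$, and $g_{ji}=g_{ij}^{-1}$;
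\item every vertex of $\Lambda_{ij}$ is adjacent to every vertex of $\Lambda_{kl}$ whenever the pairs $\{i,j\}$ and $\{k,l\}$ are linked on the circle.
\end{itemize}
Conversely, such data imply $g_1\cdots g_n=1$. Their existence is expressed by a formula in the sorts $A_{\Lambda'}$ with $\Lambda'\subsetneq\Lambda$, as required.
\end{proof}

\end{document}
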